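\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{propi}{Proposition}
\renewcommand{\thepropi}{\Alph{propi}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\1{\mathbf 1}
\def\eps{\varepsilon}

\begin{document}
\title{About the scaling limit of the Edge Reinforced Random Walk on $\Z^d$: a second phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the scaling limit of the linearly Edge Reinforced Random Walk (ERRW) on $\Z^d$, $d\geq 3$, for every initial weight $a$ at which it is transient. The walk is diffusive if $a>1/(4d-2)$. If $a<1/(4d-2)$, it travels a distance $n^{\kappa/2}$ in time $n$, where $\kappa=(2d-1)a+1/2<1$, and it converges to the fractional kinetics process. At the threshold, the limit is Brownian after a logarithmic correction. We prove that the subdiffusive regime is not empty in high dimension. There, the ERRW has three phases, and transience does not imply diffusivity. The proofs rely on the martingale $(\psi_n)_{n\in\N}$ of Sabot and Zeng. Whenever the ERRW is transient, we show that this martingale is bounded in $L^p$ if and only if $p<1+2da$.
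\end{abstract}

\section{Introduction and first definitions}

Let $d\geq 3$ and $a>0$. The linearly Edge Reinforced Random Walk (ERRW) of Coppersmith and Diaconis \cite{CD} is the nearest-neighbour process $(X_n)_{n\in\N}$ on $\Z^d$ defined as follows. It starts from $0$. At each step, it crosses an adjacent edge $e$ with probability proportional to $a$ plus the number of earlier crossings of $e$, in either direction. Sabot and Tarrès \cite{ST} identified it with the discrete skeleton of the Vertex Reinforced Jump Process (VRJP) with independent Gamma weights. This link led to the following picture.
\begin{itemize}
\item The ERRW is recurrent for small $a$ \cite{ACK,ST} and transient for large $a$ \cite{DST}. By a monotonicity theorem of Poudevigne \cite{Pou}, a single critical weight $a_c(d)$ separates these two behaviours.
\item Sabot and Zeng \cite{SZ} constructed a positive martingale $(\psi_n)_{n\in\N}$ whose limit vanishes exactly in the recurrent case. For $a$ large enough, they deduced an invariance principle from moment bounds on it.
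\end{itemize}
In \cite{Rap}, Rapenne asked for which $p$ the martingale of the VRJP is bounded in $L^p$, and whether the diffusive regime is the whole transient regime. He proved uniform integrability on $\Z^d$, and boundedness in every $L^p$ on trees. Berger, Legrand, Poudevigne and Sabot \cite{BLPS} obtained all the moments above the critical point of slabs when $d\geq4$. They conjectured that, for constant weights, this holds throughout the transient phase.

In this paper we answer both of Rapenne's questions for the ERRW. The outcome differs from the one expected for constant weights: \emph{a transient ERRW need not be diffusive}. The reason is the following. When the walk first touches an edge $e$, the $4d-2$ edges around $e$ have total weight $(4d-2)a+1$. The probability of then crossing $e$ at least $n$ times in a row is therefore of order $n^{-\kappa}$, where
\begin{equation}\label{kappa}
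\kappa=(2d-1)a+\frac12 .
\end{equation}
These sojourns have infinite mean when $a\le 1/(4d-2)$. We prove that they are the only obstruction to diffusivity, all the way down to $a_c(d)$, and we identify the resulting scaling limit. We also prove that $a_c(d)<1/(4d-2)$ in high dimension.

Fractional kinetics limits were obtained for trap models by Ben Arous and \v{C}ern\'y \cite{BAC}, and for i.i.d.\ heavy-tailed conductances by Barlow and \v{C}ern\'y \cite{BC}. The conductances of the ERRW have long-range correlations and are bounded neither above nor below, so these results do not apply. Edge traps and min-cut exponents also govern the \emph{directed} reinforced walk, whose environment is i.i.d.\ Dirichlet \cite{Sab,Bou,Pou2}. That model guided our moment estimates. On trees, the speed of the ERRW was studied in \cite{Aid,QX}. To our knowledge, no transient subdiffusive phase was known for the ERRW on $\Z^d$.

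\section{Context and statement of the results}
\subsection{General notation}
A \emph{network} is a finite connected multigraph on a vertex set $U\cup\{\delta\}$, with a positive weight $W_e$ on each edge. We write $W_{xy}$ for the total weight between $x$ and $y$, and $\eta_x=W_{x\delta}$. To \emph{merge} vertices is to identify them and to discard the loops. A finite set $U\subset\Z^d$ is regarded as a network by merging $U^c$ into $\delta$. We set $V_n=[-n,n]^d\cap\Z^d$. Constants $C$ may change from line to line.

Let $IG(1,w)$ be the Inverse Gaussian law, with density $(w/2\pi x^3)^{1/2}e^{-w(x-1)^2/2x}$. If $A\sim IG(1,w)$, then
\begin{equation}\label{IG}
\E[e^{-twA/2}]=e^{-w(\sqrt{1+t}-1)},\qquad \E[Af(A)]=\E[f(1/A)],\qquad w(A+1/A-2)\sim\chi^2_1 .
\end{equation}
Hence $Q(w,s)=\E[A^s]$ satisfies $Q(w,s)=Q(w,1-s)$. Moreover, for fixed $s>0$, the ratio $Q(w,-s)/(1+1/w)^s$ is bounded away from $0$ and $\infty$.

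\subsection{The $\beta$-potential and the martingale $(\psi_n)_{n\in\N}$}
On a network, let $H=2\beta-W$ be the $U\times U$ matrix with diagonal $(2\beta_x)_{x\in U}$ and off-diagonal entries $-W_{xy}$. We put $G=H^{-1}$, $\psi=G\eta$ and $\psi(\delta)=1$. The potential $\beta$ of \cite{STZ,SZ} has the probability density
\begin{equation}\label{density}
\1\{H>0\}\,(2/\pi)^{|U|/2}\exp\Big(-\tfrac12\langle 1,H1\rangle-\tfrac12\langle\eta,G\eta\rangle+\langle\eta,1\rangle\Big)(\det H)^{-1/2}.
\end{equation}
For $\theta\in[1,\infty)^U$ and $\theta_\delta=1$, its Laplace transform is
\begin{equation}\label{laplace}
\E\Big[e^{-\sum_x(\theta_x^2-1)\beta_x}\Big]=\prod_{e=\{x,y\}}e^{-W_e(\theta_x\theta_y-1)}\prod_{x\in U}\theta_x^{-1}.
\end{equation}

On $\Z^d$, let the $W_e$ be i.i.d.\ with law $\Gamma(a,1)$. Given $W$, let $(\beta_x)_{x\in\Z^d}$ be the field whose restriction to each finite set $U$ has the law \eqref{density}. We denote by $\P$ the law of $(W,\beta)$. By \eqref{laplace}, this pair is stationary with a finite range of dependence. The objects attached to $U$ are denoted by $\psi_U$ and $\hat G_U$, and by $\psi_n$ and $\hat G_n$ when $U=V_n$.

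\begin{propi}[Theorem 1 and Section 2.5 in \cite{SZ}]\label{SZ}
Along any increasing sequence of finite sets, $\psi_U(x)$ is a martingale for the filtration $\sigma(W,\beta_U)$. Almost surely, $\psi_n$ converges to a limit $\psi$ and $\hat G_n$ increases to a finite limit $\hat G$. Either $\psi\equiv0$ a.s.\ and the ERRW is a.s.\ recurrent, or $\psi>0$ everywhere a.s.\ and the ERRW is a.s.\ transient.
\end{propi}

\subsection{Statement of the results}
Let $B$ be a standard $d$-dimensional Brownian motion. When $\kappa<1$, let $\Sigma$ be an independent subordinator with $\E[e^{-u\Sigma_t}]=e^{-tu^\kappa}$. The process $B\circ\Sigma^{-1}$ is the fractional kinetics process of index $\kappa$. We interpolate $X$ linearly. Processes converge in law for the topology of locally uniform convergence.

\begin{thm}\label{limit}
Let $d\geq3$, and assume that the ERRW with initial weight $a$ is transient, for instance that $a>a_c(d)$. Let $\kappa$ be given by \eqref{kappa}. There exists $\sigma=\sigma(d,a)\in(0,\infty)$ such that, as $n\to\infty$:
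\begin{enumerate}[(i)]
\item if $a>1/(4d-2)$, then $(n^{-1/2}X_{nt})_{t\ge0}$ converges to $\sigma B$;
\item if $a=1/(4d-2)$, then $((n/\ln n)^{-1/2}X_{nt})_{t\ge0}$ converges to $\sigma B$;
\item if $a<1/(4d-2)$, then $(n^{-\kappa/2}X_{nt})_{t\ge0}$ converges to $\sigma\, B\circ\Sigma^{-1}$.
\end{enumerate}
\end{thm}

The next theorem shows that all three cases occur.

\begin{thm}\label{highd}
We have
$$\limsup_{d\to\infty}\,2d\,a_c(d)\leq\lambda_*:=\frac{2\sqrt\pi}{\Gamma(1/4)^2}=0.2696\ldots<\frac12 .$$
Consequently, for $d$ large enough, the ERRW on $\Z^d$ has three non-empty phases. It is recurrent for $a<a_c(d)$, transient and subdiffusive for $a_c(d)<a\leq 1/(4d-2)$, and diffusive for $a>1/(4d-2)$.
\end{thm}

The main input for Theorem \ref{limit} is a moment estimate. For a finite set $S\subset \Z^d$, let $N(S)$ be the largest number of edge-disjoint infinite self-avoiding paths which start in $S$ and never come back to $S$.

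\begin{thm}\label{moments}
Assume that the ERRW is transient. If $S$ is finite and $0<p<aN(S)$, then
$$\E\Big[\min_{x\in S}\psi(x)^{1+p}\Big]<\infty\qquad\text{and}\qquad \E\Big[\min_{x\in S}\psi(x)^{-p}\Big]<\infty .$$
Moreover, for $p>1$, the martingale $(\psi_n(0))_{n\in\N}$ is bounded in $L^p$ if and only if $p<1+2da$.
\end{thm}

\begin{rem}
In the subdiffusive phase we have $2da<1$, so the martingale is uniformly integrable but not bounded in $L^2$. This is the behaviour of directed polymers that is recalled in \cite{Rap}.
\end{rem}
\begin{rem}
Theorem \ref{limit} holds in every dimension $d\geq3$. However, we do not know the smallest dimension in which its case (iii) occurs. We make no claim about recurrence at $a_c(d)$.
\end{rem}

\section{Background}
\subsection{Conditional laws and monotonicity}
\begin{propi}[Lemma 5 in \cite{SZ}]\label{schur}
On a network, let $S\subset U$ and $S'=U\setminus S$. Then $\beta_{S'}$ has the law attached to the network in which $S$ is merged with $\delta$. Given $\beta_{S'}$, the Schur complement of $H_{S',S'}$ in $H$ is distributed as the matrix $H$ of the network on $S$ with weights
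$$\check W=W_{S,S}+W_{S,S'}(H_{S',S'})^{-1}W_{S',S},\qquad \check\eta=\eta_S+W_{S,S'}(H_{S',S'})^{-1}\eta_{S'},$$
the diagonal of $\check W$ being discarded.
\end{propi}
We call this operation \emph{eliminating} $S'$. It leaves $G$ and $\psi$ unchanged on $S$. The \emph{effective weight} of $S$ is $\eta^*_S=\sum_{x\in S}\check\eta_x$.

\begin{propi}[Theorems 5 and 6 in \cite{Pou}]\label{mono}
Let $\mu$ be a non-negative vector on $U\cup\{\delta\}$, and let $f$ be convex. Then $\E[f(\langle\mu,\psi\rangle)]$ can only decrease when a weight is increased, when an edge is added, or when vertices are merged and their $\mu$-masses are added.
\end{propi}
By Proposition \ref{schur}, a part of the network which hangs from a single vertex does not affect the law of $\psi$ elsewhere. Therefore $\E[f(\langle\mu,\psi\rangle)]$ can only increase when we pass to a connected subnetwork containing $\delta$ and the support of $\mu$. Convex functions such as $x\mapsto x^{-p}$ are allowed, by monotone approximation. Proposition \ref{schur} also shows that, on a path ending at $\delta$, the value of $\psi$ at the other end is a product of independent $IG(1,W_e)$ variables.

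The following facts are known; see \cite{SZ} and Lemmas 4.1 and 4.3 in \cite{Rap}. We recall the short proofs.
\begin{lem}\label{basic}
On a network, the following holds.
\begin{enumerate}[(i)]
\item For $S\subset U$, there is a random convex combination $\bar\psi_S$ of $(\psi(x))_{x\in S}$ whose law given $\beta_{U\setminus S}$ is $IG(1,\eta_S^*)$. It is distributed as the value of $\psi$ at the vertex obtained by merging $S$. In particular, $\E[\bar\psi_S^{\,1+p}]=\E[\bar\psi_S^{\,-p}]$. If $S=\{o\}$, then $\bar\psi_S=\psi(o)=\eta_o^*G(o,o)$.
\item Inserting a factor $\psi(x)$ in the expectation \eqref{laplace} multiplies it by $\theta_x$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\bar\psi_S=\langle\check\eta,\psi\rangle/\eta_S^*=\langle\check\eta,G\check\eta\rangle/\eta^*_S$. The function \eqref{density} remains a probability density when $\check\eta$ is multiplied by $\sqrt{1+t}$. This gives the Laplace transform in \eqref{IG}. Merging $S$ changes neither $\eta_S^*$ nor the law of $\beta_{U\setminus S}$, which proves (i).

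For (ii), tilt the law of $\beta$ by the exponential in \eqref{laplace}. Then $(\theta_x^2\beta_x)_{x\in U}$ has the law attached to the weights $\theta_x\theta_yW_{xy}$. The corresponding field is $\psi/\theta$, and it has mean one by (i).
\end{proof}

\subsection{The ERRW as a mixture of Markov chains}
Consider a network with independent weights $W_e\sim\Gamma(a_e,1)$, and put $a_x=\sum_{e\ni x}a_e$. For $e=\{x,y\}$ and $x\in U$, define
\begin{equation}\label{cond}
c_e=W_e\psi(x)\psi(y),\qquad \pi_x=\sum_{e\ni x}c_e=2\beta_x\psi(x)^2 .
\end{equation}
For $o\in U$, let $\P_o=\psi(o)\P$. The next lemma is a form of the representation of \cite{ST}.

\begin{lem}\label{mixture}
Under $\P$, we have $\beta_x\sim\Gamma((a_x+1)/2,1)$. Under $\P_o$, we have $\beta_o\sim\Gamma(a_o/2,1)$, and the walk with conductances $c$, started at $o$ and stopped at $\delta$, is the ERRW with initial weights $(a_e)$.
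\end{lem}
\begin{proof}
Let $(n_e)$ be non-negative integers and $n_x=\sum_{e\ni x}n_e$. By \eqref{laplace} and Lemma \ref{basic}(ii),
$$\E\Big[\psi(z)\prod_eW_e^{n_e}\,e^{-\sum_x(\theta_x^2-1)\beta_x}\Big]=\prod_e\frac{\Gamma(a_e+n_e)}{\Gamma(a_e)}\prod_{x\in U}\theta_x^{-(a_x+n_x+1-\1\{x=z\})}.$$
Taking $n_e=0$ and $z=\delta$ or $z=o$ gives the two Gamma laws.

Now consider a path from $o$ to $z$ which crosses each edge $e$ exactly $n_e$ times and leaves each vertex $x$ exactly $v_x$ times. Its probability is $\E[\psi(z)\prod_eW_e^{n_e}\prod_x(2\beta_x)^{-v_x}]$. We have $n_x-\1\{x=z\}=2v_x-\1\{x=o\}$. The negative moments of the Gamma law show that this probability equals
$$\prod_e\frac{\Gamma(a_e+n_e)}{\Gamma(a_e)}\ \prod_{x\in U}\ \prod_{k=0}^{v_x-1}\frac1{a_x+2k+\1\{x\ne o\}} .$$
This is the probability of the path for the ERRW.
\end{proof}

\section{The moments of the martingale}
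In Sections 4 to 6, we assume that the ERRW on $\Z^d$ is transient, so that $\psi>0$ a.s.

By Lemma \ref{basic} and \eqref{IG}, we have $\E[\psi_n(x);\psi_n(x)>M]=\P(\psi_n(x)<1/M)$. Hence the martingale is uniformly integrable, as in Theorem 1 of \cite{Rap}, and $\psi_U(x)=\E[\psi(x)\,|\,W,\beta_U]$ for every finite $U\ni x$. This has two consequences.
\begin{itemize}
\item The limit $\psi$ does not depend on the exhaustion. Thus the conductances $c$, defined on $\Z^d$ by \eqref{cond}, are stationary, ergodic and invariant in law under the symmetries of the lattice.
\item Lemma \ref{mixture} extends to $\Z^d$. The ERRW is the walk with conductances $c$ under $\psi(0)\P$.
\end{itemize}
For $S\subset V_n$, let $\psi_n^S$ be the value of $\psi$ at the merged vertex in the network $V_n/S$.

\medskip\noindent\textbf{Strategy of the proof of Theorem \ref{moments}.} We first show that $\psi_n^S$ has high negative moments when $S$ is large. The argument is a submultiplicativity estimate, in the spirit of \cite{Junk,BLPS}. It is run along the returns of the walk, where reinforcement can only increase the weights. We then transport this bound to small sets along disjoint paths.

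\begin{lem}\label{large}
For every $p>0$, there exists $m$ such that $\sup_n\E[(\psi_n^S)^{-p}]<\infty$ whenever $|S|\geq m$.
\end{lem}
\begin{proof}
\textbf{Step 1.} Whenever $x+V_r\subset V_n$, we have
$$\E|\psi_n(x)-\psi_{x+V_r}(x)|\leq\E|\psi(0)-\psi_r(0)|,$$
and the right-hand side tends to $0$ as $r\to\infty$. The variables $\psi_{x+V_r}(x)$ are identically distributed with mean one, and they have a finite range of dependence. By the weak law of large numbers and Proposition \ref{mono},
$$\sup_n\E|\psi_n^S-1|\leq\limsup_n\E\Big|\frac1{|S|}\sum_{x\in S}\psi_n(x)-1\Big|\xrightarrow[|S|\to\infty]{}0 .$$
By Proposition \ref{mono} again, the same bound holds for arbitrary Gamma parameters $a_e\geq a$.

Let $o$ be the merged vertex, and let $\mathcal C=1/G(o,o)=\eta_o^*/\psi(o)$. The law of $\psi(o)$ given $\eta_o^*$ is $IG(1,\eta_o^*)$. So the bound above forces $\eta_o^*$ to be large in probability. It also shows that $\P_o$ is close to $\P$ in total variation. Fix $\eps\in(0,1/3)$. If $|S|$ is large enough, we obtain
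\begin{equation}\label{Clarge}
\P_o(\mathcal C\leq\eps^{-2})\leq\eps\qquad\text{for all $n$ and all parameters }a_e\geq a.
\end{equation}

\textbf{Step 2.} Let $R$ be the number of returns of the ERRW to $o$ before it hits $\delta$. Given the environment, the expected number of visits to $o$ is $2\beta_oG(o,o)$. Therefore $R$ is geometric, with escape probability $\zeta=\mathcal C/2\beta_o$. Since $\E_o[2\beta_o]=a_o$, inequality \eqref{Clarge} gives
$$P(R\geq\lceil a_o\rceil)\leq 2\eps+e^{-1/\eps}\leq3\eps$$
for all parameters $a_e\geq a$.

Now take $a_e=a$. After its $k$-th return, the walk is an ERRW started at $o$ with larger weights, whose sum at $o$ is $a_o+2k$. Hence $P(R\geq 3k+\lceil a_o\rceil\mid R\geq k)\leq3\eps$. By iteration,
$$P(R\geq k)\leq Ck^{-q},\qquad q=\log_3(1/3\eps),$$
where $C$ does not depend on $n$.

\textbf{Step 3.} For $k\geq2$, we have $\P_o(\zeta\leq1/k)\leq4P(R\geq k)$. Choose $\eps$ such that $q>2p$, and take $S$ so large that, in addition, $a_o>4p$. Then $\E_o[\zeta^{-2p}]$ and $\E_o[\beta_o^{-2p}]$ are bounded in $n$. By the Cauchy--Schwarz inequality, so is $\E_o[\mathcal C^{-p}]$. The variable $\eta_o^*$ has the same law under $\P_o$ and under $\P$, and $\E_o[\mathcal C\,|\,\eta_o^*]=\eta_o^*$. By Jensen's inequality, $\E[(\eta_o^*)^{-p}]$ is bounded in $n$. The lemma follows, since $\E[\psi(o)^{-p}]=\E[Q(\eta_o^*,-p)]$.
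\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
Let $\gamma_1,\dots,\gamma_N$ be edge-disjoint paths as in the definition of $N=N(S)$. Let $S_r$ and $E_r$ be the first $m$ vertices of $\gamma_r$ outside $S$ and its first $m$ edges. We work in $V_n/S$, with merged vertex $o$.

The equation $H\psi=\eta$ gives $\psi(x)\geq W_e\psi(y)/2\beta_x$ for every edge $e=\{x,y\}$. Thus, for every $r$,
$$\psi(o)\geq\prod_{e\in E_r}(1\wedge W_e)\prod_{x\in S_r\cup\{o\}}(1\vee2\beta_x)^{-1}\ \max_{S_r}\psi .$$
Take the geometric mean of these $N$ inequalities and raise it to the power $-p$. The result has three kinds of factors.
\begin{itemize}
\item The factor $\prod_r\prod_{e\in E_r}(1\wedge W_e)^{-p/N}$ belongs to $L^{1+\eps}$ for some $\eps>0$ which does not depend on $m$. Indeed, the edges are distinct and $p/N<a$.
\item The variables $\beta_x$ have all moments, by Lemma \ref{mixture}.
\item We have $\max_{S_r}\psi\geq\bar\psi_{S_r}$. By Lemma \ref{basic}(i) and Proposition \ref{mono}, the negative moments of $\bar\psi_{S_r}$ are at most those of $\psi_n^{S_r}$. By Lemma \ref{large}, they are bounded up to any prescribed order if $m$ is large.
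\end{itemize}
By Hölder's inequality, $\E[(\psi^S_n)^{1+p}]=\E[(\psi_n^S)^{-p}]$ is bounded in $n$. In $V_n$, the variable $\bar\psi_S$ has the law of $\psi_n^S$, and it lies between $\min_S\psi_n$ and $\max_S\psi_n$. Fatou's lemma gives the first statement.

Since $N(\{0\})=2d$, the martingale is bounded in $L^p$ for $p<1+2da$. Conversely, $\psi_0(0)$ is an $IG(1,w)$ variable with $w\sim\Gamma(2da,1)$. Its moment of order $p$ is infinite when $p\geq1+2da$.
\end{proof}

We will need $N(S)$ in three cases. If $S$ lies in a coordinate hyperplane, we obtain edge-disjoint paths by leaving this hyperplane orthogonally. There are two such paths from each point of $S$, and one from each neighbour of $S$ in the hyperplane. Hence
\begin{equation}\label{N}
N(S)\geq4d-2\ \text{ for an edge},\qquad N(S)\geq 6d-5\ \text{ for a connected set of three vertices}.
\end{equation}
In general $N(S)\geq|S|^{1/d}$, because some coordinate takes at least $|S|^{1/d}$ values on $S$. Finally, since $\pi_x=2\beta_x\psi(x)^2$, Theorem \ref{moments} implies
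\begin{equation}\label{minpi}
\min_{x\in S}\pi_x\in L^r\qquad\text{for every } r<\big(1+aN(S)\big)/2 .
\end{equation}

\section{Preliminary lemmas on the conductances}
\subsection{The law of one conductance given all the others}
Let $e=\{i,j\}$. Put $b_i=\pi_i-c_e$, $b_j=\pi_j-c_e$ and $\alpha=da+1/2$. Let $C_e$ be the wired effective conductance between $i$ and $j$ in $\Z^d$ with the edge $e$ removed. These quantities do not depend on $c_e$, and $C_e\leq b_i\wedge b_j$. The next lemma is an infinite-volume form of the formula of Coppersmith and Diaconis.

\begin{lem}\label{DLR}
The walk with conductances $c$ is a.s.\ transient. Under $\P$, the law of $c_e$ given $(c_f)_{f\neq e}$ is
$$K_e(dt)=\frac1{Z_e}\,t^{a-1}(t+b_i)^{-\alpha}(t+b_j)^{-\alpha}(t+C_e)^{1/2}\,dt,$$
where $Z_e$ is a normalizing constant. This density is at most $t^{-1-\kappa}/Z_e$, and it is equivalent to $t^{-1-\kappa}/Z_e$ as $t\to\infty$.
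\end{lem}
\begin{proof}
We first work in $V_n$, with the conductances $c^{(n)}$ built from $\psi_n$. Given $W$, the field $u=\ln\psi_n$ has the following density, up to a factor which does not depend on $W$ \cite{ST,STZ}:
$$\exp\Big(-\sum_xu_x-\sum_{f=\{x,y\}}W_f\big(\cosh(u_x-u_y)-1\big)\Big)\sqrt{D(c^{(n)})},\qquad D(c)=\sum_{T\text{ spanning tree}}\ \prod_{f\in T}c_f .$$
Multiply it by the Gamma densities of the weights, and change variables from $(W,u)$ to $(c^{(n)},\psi_n)$. We have $\sum_fW_f\cosh(u_x-u_y)=\sum_x\pi_x/2\psi_n(x)^2$, where the sum includes $\delta$. So each $\psi_n(x)$ can be integrated out. The density of $c^{(n)}$ is therefore proportional to
$$e^{-\pi_\delta/2}\,\sqrt{D(c)}\ \prod_fc_f^{a-1}\prod_{x\in V_n}\pi_x^{-\alpha}.$$
By Kirchhoff's formula, $D(c)$ is proportional to $c_e+C_e$ as a function of $c_e$. This proves the formula for $K_e$ in $V_n$.

The Green function of $c^{(n)}$ is $g_n(x,y)=\hat G_n(x,y)/\psi_n(x)\psi_n(y)$, and
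$$\big(c_e^{(n)}+C_e^{(n)}\big)^{-1}=g_n(i,i)+g_n(j,j)-2g_n(i,j).$$
The Green function of $c$ killed outside $V_n$ is $\hat G_n(x,y)/\psi(x)\psi(y)$. Both Green functions converge to $\hat G(x,y)/\psi(x)\psi(y)$, which is finite. Hence $c$ is transient, and $C_e^{(n)}\to C_e$ a.s. The kernel $K_e$ is continuous in $(b_i,b_j,C_e)$. Testing against bounded continuous local functions, we can therefore let $n\to\infty$. The last sentence of the lemma follows from $C_e\leq b_i$ and $a-2\alpha+1/2=-\kappa$.
\end{proof}

\begin{lem}\label{tail}
We have $1/Z_e\in L^{1+\eps}$ for some $\eps>0$. Consequently, $\P(c_e>t)\sim\kappa^{-1}\E[1/Z_e]\,t^{-\kappa}$ as $t\to\infty$.
\end{lem}
\begin{proof}
Let $b_-=b_i\wedge b_j$ and $b_+=b_i\vee b_j$. Restricting the integral which defines $Z_e$ to $[b_-,2b_-]$, we get
$$1/Z_e\leq C\,b_+^{\alpha}\,b_-^{\kappa-\alpha},\qquad\text{where }\ \kappa-\alpha=(d-1)a>0.$$
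Each conductance $c_{xy}$ is at most $\pi_x\wedge\pi_y$. By \eqref{N} and \eqref{minpi}, we thus have $b_+\in L^r$ for every $r<\kappa$. Moreover, some neighbour $k\neq j$ of $i$ satisfies $\min(\pi_i,\pi_j,\pi_k)\geq b_-/2d$. Hence $b_-\in L^r$ for every $r<\kappa'$, where $\kappa'=(1+(6d-5)a)/2>\kappa$. Since $\alpha/\kappa+(\kappa-\alpha)/\kappa'<1$, Hölder's inequality gives the first claim. The second follows from Lemma \ref{DLR} by dominated convergence.
\end{proof}

\subsection{Heavy edges and small conductances}
Fix a large integer $m$. Let $\underline c_e$ be the maximum of $\min_{f\in\mathcal T}c_f$ over all connected sets $\mathcal T$ of $m$ edges which contain $e$. We say that $e$ is \emph{heavy} if $c_e>\underline c_e$. Otherwise $e$ is \emph{light}, and then $c_e=\underline c_e$. In a connected set of $m$ edges, an edge of smallest conductance is light. Therefore \emph{every cluster of heavy edges has fewer than $m$ edges}.

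The \emph{cluster} of a vertex is the set of vertices joined to it by heavy edges. Let $\mathcal K_e$ be the union of the clusters of the two endpoints of $e$, and put
$$\Xi_e=|\mathcal K_e|+\sum_{x\in\mathcal K_e,\ y\notin\mathcal K_e}c_{xy}.$$
All the edges in this sum are light. By \eqref{minpi}, the variable $\underline c_e$ has moments of any prescribed order if $m$ is large. Using Lemma \ref{tail}, we choose $m$ once and for all so that
\begin{equation}\label{Xi}
\E[\underline c_e]<\infty\qquad\text{and}\qquad\E[\Xi_e/Z_e]<\infty .
\end{equation}

\begin{lem}\label{small}
There exists $k$ such that $\E[1/\max_{e\in F}c_e]<\infty$ for every set $F$ of $k$ edges.
\end{lem}
\begin{proof}
The set $F$ contains at least $k/4d$ pairwise disjoint edges. Assume that they all satisfy $c_e\leq t$. Then either $k/8d$ of their weights are at most $t^{1/3}$, or $\psi\leq t^{1/3}$ at $k/8d$ of their endpoints. For $k$ large, both events have probability $O(t^2)$ as $t\to0$. For the second one, this follows from Theorem \ref{moments}.
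\end{proof}

\section{The scaling limit}
Let $(Y_s)_{s\geq0}$ be the continuous-time walk which crosses each adjacent edge $e$ at rate $c_e$. Its law when started from $x$ is $P^c_x$. We write $\mathbf P=\P\otimes P_0^c$, and $\tau_x$ denotes the translation by $x$.

The minimal process is symmetric for the counting measure. So the expected number of light edges crossed before time $s$ and before explosion is at most $2ds\,\E[\underline c_e]$. Since clusters are finite, $Y$ does not explode. The process $(\tau_{Y_s}c)_{s\geq 0}$ is then stationary, reversible and ergodic under $\mathbf P$. The ERRW is the jump chain of $Y$ under $\psi(0)\mathbf P$.

\medskip\noindent\textbf{Strategy of the proof of Theorem \ref{limit}.} We show that $Y$ is always diffusive. The number of its jumps before time $s$ is close to the clock
$$\mathcal A(s)=\int_0^s\pi_{Y_r}\,dr .$$
Until $Y$ touches an edge $e$, its trajectory does not depend on $c_e$. By Lemma \ref{DLR}, each new edge is therefore a deep trap with an explicit conditional probability. This replaces the independence of the conductances used in \cite{BC}.

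\subsection{An invariance principle for $Y$}
Put $B_n(t)=Y_{nt}/\sqrt n$. We follow the method of \cite{KV,DFGW}, after modifying the coordinates so as to allow $\E[c_e]=\infty$.

\begin{prop}\label{IP}
There exist $\sigma_0\in(0,\infty)$ and a process $M$ with the following properties. For $\P$-a.e.\ $c$, the process $(M_{nt}/\sqrt n)_{t\geq 0}$ converges to $\sigma_0B$ under $P_0^c$. For every $T>0$, $\sup_{t\leq T}|B_n(t)-M_{nt}/\sqrt n|\to0$ in $\mathbf P$-probability.
\end{prop}
\begin{proof}
\textbf{Step 1.} Let $\mathcal H$ be the Hilbert space of functions $v(c,z)$, defined for $z\sim0$, such that $v(\tau_zc,-z)=-v(c,z)$ and
$$\|v\|^2=\E\Big[\sum_{z\sim 0}c_{0z}\,v(c,z)^2\Big]<\infty.$$
Let $\bar x$ be the barycentre of the cluster of $x$, and let $h(x)$ be the first coordinate of $\bar x$. The field $h(x)-x_1$ is bounded and stationary, and $h$ is constant along heavy edges. Hence $\nabla h\in\mathcal H$ by \eqref{Xi}.

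Consider the functions $g(x)=h(x)+\chi(\tau_xc)$, where $\chi$ is bounded and $\nabla\chi\in\mathcal H$. Let $v$ be the element of smallest norm in the closure of the set of their gradients. It is orthogonal to all these $\nabla\chi$. Every bounded $\chi$ supported on $\{\pi_0\leq L\}$ is allowed, for any $L$. It follows that $\sum_zc_{0z}v(c,z)=0$ a.s.

The sum of $v$ along the jumps of $Y$ is thus a square-integrable martingale with stationary ergodic increments. Doing the same for each coordinate defines $M$. The martingale central limit theorem applies under $P_0^c$. By symmetry, the limiting covariance is $\sigma_0^2\mathrm{Id}$, with $\sigma_0=\|v\|$.

\textbf{Step 2.} Let $w\in\mathcal H$, and let $J_s$ be the sum of $w$ along the jumps up to time $s$. Fix a time horizon $L$. Let $\mathcal M$ be the compensated version of $J$, and let $\hat{\mathcal M}$ be the same martingale for the trajectory reversed on $[0,L]$. The two compensators cancel, so that $2J_s=\mathcal M_s-(\hat{\mathcal M}_L-\hat{\mathcal M}_{L-s})$. By Doob's inequality,
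$$\mathbf E\Big[\sup_{s\leq L}J_s^2\Big]\leq CL\|w\|^2 .$$
Take $w=\nabla g-v$, whose norm can be made arbitrarily small. Then $J$ differs from the first coordinate of $Y-M$ by a bounded amount. This proves the approximation of $B_n$.

\textbf{Step 3.} It remains to prove that $\sigma_0>0$. Let $k$ be given by Lemma \ref{small}. Consider the box $[0,2k)\times[0,k)^{d-1}$ and its sections $\{l\}\times[0,k)^{d-1}$. Among the sections with $0\leq l<k$, choose the one whose smallest conductance is the largest, and call its corner $z=(l,0)$. Define $z'$ in the same way from the sections with $k\leq l<2k$. Among the lines of the box which are parallel to the first axis, choose again the one whose smallest conductance is the largest.

The two chosen sections and the chosen line contain a self-avoiding path from $z$ to $z'$. Each of the three choices was made among at least $k$ disjoint sets of edges. By Lemma \ref{small}, the resistance $\mathcal R$ of this path is therefore integrable. By stationarity, $\E[g(z')-g(z)]=k$ for every $g$ as in Step 1. The Cauchy--Schwarz inequality gives $k^2\leq C\,\E[\mathcal R]\,\|\nabla g\|^2$. Hence $\|v\|>0$.
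\end{proof}

\subsection{Visits to a trap}
Let $T_e$ and $T_e'$ be the first and last times at which $Y$ is at an endpoint of $e$. Let $\ell_e(s)$ be the time spent at these two vertices before time $s$, and let $\ell_e=\ell_e(\infty)$. Thus $\mathcal A(s)=\sum_ec_e\ell_e(s)$. We put
$$q_e=\frac12\sum_{x\in e,\ y\notin e}c_{xy}\,P^c_y(T_e=\infty).$$
This quantity is positive and does not depend on $c_e$.

\begin{lem}\label{trap}
\begin{enumerate}[(i)]
\item Fix $(c_f)_{f\ne e}$ and $x\in e$. Under $P_x^c$, the time $T_e'$ and the diameter of $Y([0,T_e'])$ are tight, uniformly in $c_e$. As $c_e\to\infty$, the law of $\ell_e$ converges to the exponential law of rate $q_e$.
\item Let $\Theta_e\geq0$ be a function of $c$, covariant under the translations and symmetries of $\Z^d$. For $0\leq r\leq r'$,
$$\mathbf E\Big[\sum_e\Theta_e\1\{r\leq T_e\leq r'\}\Big]\leq d\,(1+r'-r)\,\E[\Theta_e\Xi_e].$$
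\item We have $2q_e\leq\Xi_e$. If $\E[\Theta_e\Xi_e]<\infty$, then $s^{-1}\sum_e\Theta_e\1\{T_e\leq s\}$ converges to $2d\,\E[q_e\Theta_e]$ in $L^1(\mathbf P)$ as $s\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The law of an excursion away from $e=\{i,j\}$ depends on its starting point, but not on $c_e$. From either endpoint, it never returns with positive probability, because $c$ is transient and $\Z^d\setminus e$ is connected. The time spent in $e$ before each excursion is dominated by an exponential variable of rate $b_i\wedge b_j$. This gives tightness. The trace of $Y$ on $e$ is a two-state chain which jumps at rate at least $c_e$. It is killed at two fixed rates whose average is $q_e$. This gives the limit of $\ell_e$.

(ii) If $r\leq T_e\leq r'$, then either $Y_r\in\mathcal K_e$, or $Y$ enters $\mathcal K_e$ during $(r,r']$. Since the counting measure is invariant,
$$\sum_xP_x^c(r\leq T_e\leq r')\leq(1+r'-r)\,\Xi_e .$$
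Multiply by $\Theta_e$, take the expectation and use translation invariance.

(iii) By reversibility,
$$\sum_xP_x^c(T_e\leq s)=2+\int_0^s\sum_{x\in e,\,y\notin e}c_{xy}P^c_y(T_e>r)\,dr\ \sim\ 2q_es\qquad(s\to\infty).$$
Together with the previous display, this gives $2q_e\leq\Xi_e$. It also gives the convergence of the expectations, by dominated convergence. The sum of $\Theta_e$ over the edges touched during a time interval is subadditive in this interval. Kingman's theorem concludes the proof.
\end{proof}

We will use the following identity. Assume that $0\notin e$. Let $V$ be a function of $(c_f)_{f\neq e}$ and of $(Y_s)_{s\leq T_e}$ which vanishes when $T_e=\infty$. Let $F$ be a function of $c$ and of the trajectory after time $T_e$. Under $P_0^c$, the law of $(Y_s)_{s\leq T_e}$ does not depend on $c_e$. By Lemma \ref{DLR} and the Markov property,
\begin{equation}\label{key}
\mathbf E[VF]=\mathbf E\Big[V\int E_{Y_{T_e}}^{c^{e,y}}[F]\,K_e(dy)\Big],
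\end{equation}
where $c^{e,y}$ is obtained from $c$ by replacing $c_e$ with $y$.

\subsection{The clock}
\begin{prop}\label{clock}
\begin{enumerate}[(i)]
\item Let $\kappa<1$. Put $\Sigma_n(t)=n^{-1/\kappa}\mathcal A(nt)$ and
$$\gamma=2d\,\Gamma(\kappa)\Gamma(1-\kappa)\,\E[q_e^{1-\kappa}/Z_e]\in(0,\infty).$$
Let $0\leq s<t$ and $u>0$. Let $V_n$ be uniformly bounded functions of $(B_n(r),\Sigma_n(r))_{r\leq s}$ and of a fixed finite family of conductances. Then
$$\mathbf E\big[V_n\,e^{-u(\Sigma_n(t)-\Sigma_n(s))}\big]-e^{-\gamma u^\kappa(t-s)}\,\mathbf E[V_n]\xrightarrow[n\to\infty]{}0 .$$
\item If $\kappa=1$, then $\mathcal A(n)/(n\ln n)$ converges to $\gamma=2d\,\E[1/Z_e]$ in $\mathbf P$-probability.
\end{enumerate}
\end{prop}
\begin{proof}
In case (i), the constant $\gamma$ is finite because $q_e^{1-\kappa}\leq\Xi_e$. Put $b=n^{1/\kappa}$ and fix $\eps>0$. We call $e$ \emph{deep} if $c_e>\eps b$. By Lemma \ref{DLR},
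\begin{equation}\label{deep}
K_e((\eps b,\infty))\leq \frac{C_\eps}{nZ_e}.
\end{equation}

\textbf{Step 1: the other edges are negligible.} By stationarity and Lemma \ref{tail}, the edges which are not deep contribute to $\mathbf E[\Sigma_n(t)]$ the amount
$$2d\,nt\,b^{-1}\,\E[c_e;c_e\leq\eps b]\leq Ct\eps^{1-\kappa}.$$
It is therefore enough to study
$$\Pi(r)=\exp\Big(-\frac ub\sum_{e\text{ deep}}c_e\big(\ell_e(r)-\ell_e(ns)\big)\Big),\qquad r\geq ns,$$
and to let $\eps\to0$ after $n\to\infty$.

\textbf{Step 2: deep edges are visited one at a time.} We have
$$1-\Pi(nt)=\sum_{e\text{ deep}}\int_{ns}^{nt}\Pi(r)\frac{uc_e}{b}\,d\ell_e(r),$$
and each term is at most $1$. A deep edge with $T_e\leq nt$ is called \emph{bad} if $[T_e,T'_e]$ contains $ns$ or $nt$, or if $Y$ touches another deep edge during $[T_e,T_e']$. For a deep edge which is not bad, the integral can be computed exactly. This gives
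\begin{equation}\label{telescope}
\Big|1-\Pi(nt)-\sum_{e\text{ deep},\ ns<T_e\leq nt}\Pi(T_e)\big(1-e^{-uc_e\ell_e/b}\big)\Big|\leq\#\{\text{bad edges}\}.
\end{equation}

Let $\delta_n(e)$ be the supremum, over $x\in e$ and over the value of $c_e$, of the $P_x^c$-probability that $T'_e>\sqrt n$ or that another deep edge is touched before $T_e'$. By Lemma \ref{trap}(i), $\delta_n(e)\to0$ a.s. If $e$ is bad and the event defining $\delta_n(e)$ does not occur after $T_e$, then $T_e$ is within distance $\sqrt n$ of $ns$ or $nt$. Any fixed edge, in particular one containing $0$, is deep with a probability which tends to $0$. Combining \eqref{key}, \eqref{deep} and Lemma \ref{trap}(ii), we obtain
$$\mathbf E[\#\{\text{bad edges}\}]\leq C\,\E\big[(\delta_n(e)+n^{-1/2})\,\Xi_e/Z_e\big]+o(1).$$
This tends to $0$ by \eqref{Xi}.

\textbf{Step 3: the main term.} Except for finitely many edges, whose contribution is $o(1)$, the variable $V_n\Pi(T_e)\1\{ns<T_e\leq nt\}$ depends only on $(c_f)_{f\neq e}$ and on the trajectory up to $T_e$. By \eqref{key}, we may thus replace $\1\{e\text{ deep}\}(1-e^{-uc_e\ell_e/b})$ by $h_n(e,Y_{T_e})$, where
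$$h_n(e,x)=\int_{\eps b}^\infty E_x^{c^{e,y}}\big[1-e^{-uy\ell_e/b}\big]K_e(dy).$$
By \eqref{deep}, we have $nh_n(e,x)\leq C_\eps/Z_e$. By Lemmas \ref{DLR} and \ref{trap}(i), for both $x\in e$,
$$nh_n(e,x)\longrightarrow\Theta_e:=\frac1{Z_e}\int_\eps^\infty\frac{uy}{uy+q_e}\,y^{-1-\kappa}\,dy\qquad\text{a.s.}$$
Lemma \ref{trap}(ii) and dominated convergence now give
$$\mathbf E\big[V_n(1-\Pi(nt))\big]=\mathbf E\Big[V_n\,\frac1n\sum_{ns<T_e\leq nt}\Pi(T_e)\Theta_e\Big]+o(1).$$

Let $\vartheta=2d\,\E[q_e\Theta_e]$. By Lemma \ref{trap}(iii) and monotonicity, $n^{-1}\sum_e\Theta_e\1\{T_e\leq nr\}$ converges to $\vartheta r$, uniformly in $r\leq t$ and in $L^1$. The function $\Pi$ is monotone with values in $[0,1]$. An integration by parts then shows that $\varphi_n(t)=\mathbf E[V_n\Pi(nt)]$ satisfies
$$\varphi_n(t)=\mathbf E[V_n]-\vartheta\int_s^t\varphi_n(r)\,dr+o(1)\qquad\text{for every }t>s .$$
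The error term is bounded, so that $\varphi_n(t)-e^{-\vartheta(t-s)}\mathbf E[V_n]\to0$. As $\eps\to0$, the constant $\vartheta$ increases to $\gamma u^\kappa$. This proves (i).

\textbf{Step 4: the case $\kappa=1$.} Put $b=n\ln n$. By \eqref{key} and Lemma \ref{trap}(ii), the probability of touching an edge with $c_e>b$ before time $n$ is at most $Cn/b+o(1)$. By Lemma \ref{tail}, the remaining edges contribute $\gamma+o(1)$ to the mean of $\mathcal A(n)/b$. Jensen's inequality gives
$$\liminf_n\mathbf E[e^{-u\mathcal A(n)/b}]\geq e^{-u\gamma}.$$

For the reverse bound, call $e$ deep if $c_e>b^\eps$, and define $\Pi$ and $\delta_n$ accordingly. In the sum in \eqref{telescope}, keep only the edges such that $T_e<nt-\sqrt n$, $T'_e-T_e\leq\sqrt n$, and no other deep edge is touched during $[T_e,T_e']$. The resulting sum is a lower bound for $1-\Pi(nt)$. Define $h_n$ with the last two restrictions, and integrate only over $b^\eps<y<b^{1-\eps}$. Lemmas \ref{DLR} and \ref{trap}(i) give, for every $L>0$,
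$$\liminf_n nh_n(e,x)\geq\Theta_e:=(1-2\eps)\,u\,\min(1/q_e,L)/Z_e .$$
We repeat Step 3 with $\min(nh_n,\Theta_e)$ in place of $nh_n$. It shows that
$$\varphi_n(t)=\mathbf E\Big[\exp\Big(-\frac ub\sum_{e\text{ deep}}c_e\ell_e(nt)\Big)\Big]$$
satisfies $\varphi_n(t)\leq\varphi_n(s)-\vartheta(t-s)\varphi_n(t)+o(1)$ for all $s<t$. Using fine subdivisions of $[0,1]$, we get $\limsup_n\varphi_n(1)\leq e^{-\vartheta}$. As $L\to\infty$ and $\eps\to0$, the constant $\vartheta$ tends to $u\gamma$. Therefore $\mathbf E[e^{-u\mathcal A(n)/b}]\to e^{-u\gamma}$, which proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{limit}}
\begin{proof}[Proof of Theorem \ref{limit}]
We work under $\psi(0)\mathbf P$. For the pair $(c,Y)$, this measure has the density $\E[\psi(0)\,|\,c]$ with respect to $\mathbf P$. By Proposition \ref{IP}, $B_n$ converges to $\sigma_0B$ under this measure too.

Let $t_k$ be the time of the $k$-th jump of $Y$, so that $X_k=Y_{t_k}$. The variable $\mathcal A(t_k)$ is a sum of $k$ independent standard exponential variables. Hence $\mathcal A(t_k)/k\to1$ a.s.

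If $\kappa>1$, then $\E[\pi_0]<\infty$ by Lemma \ref{tail}, and $\mathcal A(s)/s\to\E[\pi_0]$ by the ergodic theorem. This proves (i). In the same way, Proposition \ref{clock}(ii) proves (ii).

Let $\kappa<1$. The density $\E[\psi(0)\,|\,c]$ is a limit in $L^1$ of bounded local functions of $c$. So Proposition \ref{clock}(i) remains true under $\psi(0)\mathbf P$. Moreover, Proposition \ref{IP} and the stationarity of $\tau_{Y_{ns}}c$ show that
$$E^c_{Y_{ns}}\big[e^{i\xi\cdot(Y_{n(t-s)}-Y_0)/\sqrt n}\big]\longrightarrow e^{-\sigma_0^2|\xi|^2(t-s)/2}\qquad\text{in probability.}$$

Consider any limit point of the finite-dimensional laws of $(B_n,\Sigma_n)$ at rational times. By the two facts above, it extends to a pair of processes with the following property. In their \emph{joint} filtration, the first is a Brownian motion of variance $\sigma_0^2$, and the second is a subordinator with exponent $\gamma u^\kappa$. The exponential martingales of the first process are continuous, and those of the second have finite variation. Their products are therefore martingales, and the two processes are independent.

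The limit point is thus unique. Since the subordinator is strictly increasing, $(B_n,\Sigma_n^{-1})$ converges in law for the locally uniform topology. Take $n=k^\kappa$. Then
$$k^{-\kappa/2}X_{\lfloor kt\rfloor}=B_n\big(\Sigma_n^{-1}(t+o(1))\big),$$
where $o(1)$ is locally uniform in $t$. This proves (iii), with $\sigma=\sigma_0/\sqrt\gamma$.
\end{proof}

\section{The transient phase in high dimension}
\textbf{Strategy of the proof of Theorem \ref{highd}.} In high dimension, the edges whose weight is of order one form locally a Galton--Watson tree. The walk on this tree is transient when $2da>\lambda_*$, by the criterion of \cite{Pem,LP}. To pass from this local information to $\Z^d$, we cut the lattice into parallel fibres and eliminate them level by level. By monotonicity, $\psi_n(0)$ is then dominated by the partition function of a directed polymer. We bound a moment of order $p>1$ of this partition function, in the spirit of \cite{ED}.

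\subsection{A lemma on trees}
\begin{lem}\label{tree}
Let $\lambda'>\lambda_*$. There exists $c_0>0$ such that the following holds for every $q>0$. Give $\Z^D$ i.i.d.\ $\Gamma(a,1)$ weights, where $2Da\to\lambda'$ as $D\to\infty$. Join each vertex to $\delta$ by an edge of weight $1$, independently with probability $q$. For $D$ large enough, we can choose a finite subtree containing $0$, as a function of the weights, in which the effective weight of $0$ is at least $c_0$ with probability at least $c_0$.
\end{lem}
\begin{proof}
\textbf{Step 1.} We have $Q(w,1/2)=\sqrt{2w/\pi}\,e^wK_0(w)$, where $K_0$ is the modified Bessel function. Hence
$$\int_0^\infty Q(w,1/2)\,e^{-w}\,\frac{dw}w=\sqrt{\frac2\pi}\int_0^\infty w^{-1/2}K_0(w)\,dw=\frac1{\lambda_*}.$$
Choose a compact interval $I\subset(0,\infty)$ such that $\bar m:=\lambda'\int_IQ(w,1/2)e^{-w}dw/w>1$. Keep only the edges of $\Z^D$ whose weight lies in $I$. As $D\to\infty$, a ball of fixed radius around $0$ converges in total variation to the corresponding ball of a Galton--Watson tree. In this tree, the weights of the edges from a vertex to its children form a Poisson process of intensity $\lambda'e^{-w}dw/w$ on $I$. It is enough to treat this tree, cut at a depth which may depend on $q$.

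Regard the edges to $\delta$ as pendant edges. Let $A_e\sim IG(1,W_e)$ be independent, and let $U_x$ be the sum of $\ln A_e$ along the path from $0$ to $x$. As in Section 3.3 of \cite{Rap}, the potential $\frac12\sum_yW_{xy}e^{U_y-U_x}$ has the law of $\beta$ under $\P_0$. Indeed, a computation edge by edge gives the Laplace transform of Lemma \ref{basic}(ii). For this potential, $1/G(0,0)$ is the effective conductance $\mathcal C$ between $0$ and $\delta$ for the conductances $W_{xy}e^{U_x+U_y}$. By \eqref{IG},
$$\E[e^{-3\mathcal C/2}]=\E[e^{-\eta_0^*}].$$
So it is enough to bound $\mathcal C$ from below with positive probability, uniformly in $q$.

\textbf{Step 2.} By the many-to-one formula, the mean number of vertices at depth $l$ with $U_x\geq0$ is $\bar m^{l}\,E[e^{-S_l/2};S_l\geq0]$. Here $S$ is a non-degenerate random walk with finite variance, and it is symmetric by \eqref{IG}. This mean exceeds $1$ for some $l$. It still does, for $L$ large, if we also require that $|\ln A_e|\leq L$ along the path and that the tree has at most $L$ vertices up to depth $l$.

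By iterating this selection, we obtain a Galton--Watson process with bounded offspring and mean $\mu>1$. The conductances on the paths which connect its individuals are bounded below by a constant.

Call an individual of generation $j$ \emph{active} if it has an edge $e$ to $\delta$ with $A_e\geq1/2$. This happens with a probability $q'>0$. Send a flow $1/(q'\mu^j)$ from $0$ to $\delta$ through each active individual. The strength of the total flow has mean $1$ and second moment at most $C+1/(q'\mu^j)$. The same bound applies to the subtree of each individual, so the mean energy of the flow is at most
$$C\sum_{i\leq j}\Big(\mu^{-i}+\frac1{q'\mu^j}\Big).$$
For $j$ large, these bounds are smaller than a constant which does not depend on $q$. We conclude by the Paley--Zygmund inequality, Markov's inequality and Thomson's principle.
\end{proof}

\subsection{Proof of Theorem \ref{highd}}
\begin{proof}[Proof of Theorem \ref{highd}]
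Let $\lambda>\lambda_*$ and $a=\lambda/2d$. We show that $(\psi_n(0))_{n\in\N}$ is bounded in $L^p$ for some $p>1$ when $d$ is large. Then $\E[\psi(0)]=1$, so the ERRW is transient by Proposition \ref{SZ}. The description of the three phases follows from Theorem \ref{limit}.

Choose $\eps>0$ such that $\lambda'=(1-2\eps)\lambda>\lambda_*$, and put $k=\lfloor\eps d\rfloor$. Write $\Z^d=\Z^{d-k}\times\Z^k$. The \emph{fibre} above $w\in\N^k$ is $[-n,n]^{d-k}\times\{w\}$, and its \emph{level} is $|w|=w_1+\dots+w_k$. Each vertex has $k$ upward edges, which lead to $k$ different fibres of the next level.

Let $K$ be a large integer. At each vertex $y$, we truncate the weights of the upward edges at the $K$-th largest of them. Let $h_y$ be the sum of the truncated weights. Each of them is at most $h_y/K$. Moreover, $\P(h_y\geq1)\geq q(K)>0$ for large $d$, because $ak\to\eps\lambda/2$.

We regard each fibre as a network by sending to $\delta$ its upward edges and the edges which leave it sideways. Let $G^w$ and $\psi^w$ be the corresponding objects, sampled independently for different $w$.

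\textbf{Step 1: one fibre.} We claim that there exist $p\in(1,2]$ and $C_0$, \emph{which do not depend on $K$}, such that
\begin{equation}\label{fibre}
\E[\psi^w(x)^p]\leq C_0\qquad\text{for all $n$ and $x$, as soon as }d\geq d_0(K).
\end{equation}

Write $\Z^{d-k}=\Z^{d-2k}\times\Z^k$. The vertex $x$ has $k$ neighbours $y_1,\dots,y_k$ which lie in disjoint copies of $\Z^{d-2k}$. In each copy, take the tree given by Lemma \ref{tree} with $q=q(K)$. By Proposition \ref{mono}, we may replace the fibre with the network made of these trees, the edges $\{x,y_r\}$, and an edge of weight $h_x$ from $x$ to $\delta$. Vertices of the trees which fall outside the fibre cause no problem, since merging them with $\delta$ only decreases the moments.

Eliminate all vertices except $x,y_1,\dots,y_k$. Each $y_r$ is now joined to $\delta$ by a weight $\eta_r$. The $\eta_r$ are independent of each other, of the $W_{xy_r}$ and of $h_x$. They satisfy $\P(\eta_r\geq c_0)\geq c_0$. Except on an event of probability at most $e^{-c_0k/8}$, at least $c_0k/2$ indices satisfy $\eta_r\geq c_0$. Let $W^*$ be the largest $W_{xy_r}$ among these indices.

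Outside the exceptional event, we keep only the path through the corresponding $y_r$. On this event, we keep only the edge of weight $h_x$. For $s\in(0,1]$, we get
$$\E[\psi^w(x)^{-s}]\leq C\,\E\big[(1+1/W^*)^s;\ \text{not exceptional}\big]+Ce^{-c_0k/8}\,\E\big[(1+1/h_x)^s\big].$$
We have $\P(W_e\leq t)\leq t^a/\Gamma(1+a)$, and $\Gamma(1+a)^{-k}$ is bounded. Hence, for $t\leq1$,
$$\P(W^*\leq t,\ \text{not exceptional})\leq Ct^{ac_0k/2},\qquad\P(h_x\leq t)\leq Ck^Kt^{a(k-K)}.$$
Take $s=\min(1,c_0\eps\lambda/8)$. Since $k^Ke^{-c_0k/8}\to0$, inequality \eqref{fibre} holds with $p=1+s$.

\textbf{Step 2: comparison with a directed polymer.} Consider the network made of the fibres of level at most $kn$, with the truncated weights. By Proposition \ref{mono}, it is enough to bound $\E[\psi(0)^p]$ in this network.

We define random measures $\mu_j$, carried by level $j$ and by $\delta$. Let $\mu_0$ be the unit mass at $0$. Given $\mu_j$, each edge $e$ which leaves a fibre $w$ of level $j$ from a vertex $y$ carries the mass
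$$\sum_x\mu_j(x)\,G^w(x,y)\,W_e$$
to its other endpoint. The mass which is already at $\delta$ stays there. This defines $\mu_{j+1}$. Let $M_j$ be the total mass of $\mu_j$.

In the network made of the levels at least $j$, eliminate level $j$. By Proposition \ref{schur}, its potential has the law of the independent fibres, and $\langle\mu_j,\psi\rangle$ becomes $\langle\mu_{j+1},\psi\rangle$. The elimination adds weight to the remaining network. We remove this extra weight, which can only increase the $p$-th moment. By induction,
$$\E[\psi_n(0)^p]\leq\E[M_{kn+1}^p].$$

Let $z(w)$ be the mass which $\mu_{|w|}$ gives to the fibre $w$. Let $z(w)\Psi(w)$ be the total mass sent out by this fibre, and let $z(w)P_r(w)$ be the part sent in the $r$-th upward direction. Given the lower levels, these variables are independent for different fibres of the same level. By \eqref{fibre}, convexity and the symmetry between the $k$ directions, they satisfy, conditionally on the lower levels,
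\begin{equation}\label{P}
\E[\Psi]=1,\qquad\E[\Psi^p]\leq C_0,\qquad\E[P_r]\leq\frac1k,\qquad\sum_rP_r\leq\Psi,\qquad P_r\leq\frac\Psi K .
\end{equation}

\textbf{Step 3: the moment of the polymer.} Let $\xi_i\geq0$ be independent variables, and let $\xi_0\geq0$ be a constant. By subadditivity and concavity of $t\mapsto t^{p-1}$,
\begin{equation}\label{ros}
\E\Big[\Big(\xi_0+\sum_i\xi_i\Big)^p\Big]\leq\Big(\xi_0+\sum_i\E[\xi_i]\Big)^p+\sum_i\E[\xi_i^p].
\end{equation}
Put $u_j=\sum_{|w|=j}\E[z(w)^p]$. Then \eqref{ros} gives $\E[M_{j+1}^p]\leq\E[M_j^p]+C_0u_j$. It remains to bound $\sum_ju_j$.

Let $\mathsf S$ be the transition matrix of the walk on $\N^k$ whose steps are uniform among the basis vectors $e_1,\dots,e_k$. Put $s_l=\max_w\mathsf S^l(0,w)$, and let $z_j$ be the restriction of $z$ to level $j$. For $f\geq0$, \eqref{P} and \eqref{ros} give
$$\E[\langle f,z_{j+1}\rangle^p]\leq\E[\langle\mathsf Sf,z_j\rangle^p]+\sum_{|w|=j}\E\Big[z(w)^p\Big(\sum_rP_r(w)f(w+e_r)\Big)^p\Big].$$
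We iterate this inequality starting from $f=\1_{\{w'\}}$, and we sum over the fibres $w'$ of a given level. By \eqref{P}, the function $w'\mapsto\sum_rP_r\,\mathsf S^l(w+e_r,w')$ has sum at most $\Psi$ and maximum at most $\Psi\min(s_l,1/K)$. We obtain
\begin{equation}\label{renewal}
u_j\leq s_j^{p-1}+C_0\sum_{i<j}u_i\,\min(s_{j-1-i},1/K)^{p-1}.
\end{equation}

Fix $k_0$ such that $(p-1)(k_0-1)>2$. For $k\geq k_0$, split the $k$ directions into $k_0$ groups of almost equal size. The multinomial law of the numbers of steps in each group shows that $s_l\leq C(l+1)^{-(k_0-1)/2}$, uniformly in $k$. We can therefore choose $K$, independently of $d$, such that
$$C_0\sum_{l\geq0}\min(s_l,1/K)^{p-1}\leq\frac12 .$$
For $d$ large, summing \eqref{renewal} over $j$ gives $\sum_ju_j\leq2\sum_js_j^{p-1}$. This bound is finite and does not depend on $n$. Hence $\sup_n\E[\psi_n(0)^p]<\infty$, which concludes the proof.
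\end{proof}

\end{document}
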